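\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\p}{\mathfrak p}
\newcommand{\PP}{\mathfrak P}
\newcommand{\q}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fo}{\mathfrak o}
\newcommand{\oo}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\bG}{\mathbf G}
\newcommand{\N}{\mathrm N}
\newcommand{\gal}{\mathrm{Gal}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\rel}{\mathrm{rel}}

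\newtheorem{teo_intro}{Theorem}
\newtheorem{coroll_intro}{Corollary}
\newtheorem{teo}{Theorem}[subsection]
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\theoremstyle{remark}
\newtheorem{remark_intro}{Remark}
\newtheorem{conjecture_intro}{Conjecture}
\theoremstyle{definition}
\newtheorem*{property}{Property}

\title{The leading term conjecture\\for wildly ramified Kummer extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the equivariant Tamagawa number conjecture for the leading terms of Artin $L$-functions at $s=0$. For every odd prime $p$ we prove it for all wildly ramified extensions $\Q(\mu_p,\sqrt[p]{a})/\Q$. In particular, these non-abelian extensions satisfy the lifted root number conjecture and Chinburg's $\Omega(3)$-conjecture.

More generally, if $p$ is inert in a number field $K$, then the conjecture for a wildly ramified extension $K(\mu_p,\sqrt[p]{a})/K$ is equivalent to the conjecture for $K(\mu_p)/K$. The proof uses neither $p$-adic $L$-functions nor special units. The required congruence between class numbers and units comes from a fixed point formula for elements of order $p$ in $\mathrm{PGL}_p(K)$.
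\end{abstract}

\section{Introduction}

Let $L/K$ be a finite Galois extension of number fields with group $G$. In \cite{BrBu} Breuning and Burns attach to $L/K$ three elements of the relative algebraic $K$-group $K_0(\Z[G],\R)$. The elements $T\Omega(L/K,0)$ and $T\Omega(L/K,1)$ compare the leading terms of Artin $L$-functions at $s=0$ and $s=1$ with the Galois structure of units and of id\`ele classes. The third involves epsilon constants. By \cite[Th.~5.2]{BrBu} they satisfy
\begin{equation}\label{functional}
\psi_G^*\bigl(T\Omega(L/K,0)\bigr)-T\Omega(L/K,1)=T\Omega^{\rm loc}(L/K,1)
\end{equation}
for a natural involution $\psi_G^*$. The epsilon constant conjecture of \cite{BlBu} says that the right hand side vanishes, and Bley and Cobbe \cite{BlCo} proved this for families of wildly ramified extensions. Such results are evidence for the following conjecture, which is our subject.

\begin{conjecture_intro}\label{LTC} (cf.\ \cite{Bu}, \cite[Conj.~4.1]{BrBu})
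The element $T\Omega(L/K,0)$ of $K_0(\Z[G],\R)$ is zero.
\end{conjecture_intro}

This is the explicit form of the equivariant Tamagawa number conjecture for $(h^0(\mathrm{Spec}(L)),\Z[G])$. It is equivalent to the lifted root number conjecture \cite{GRW} and implies Chinburg's $\Omega(3)$-conjecture \cite{Ch}, see \cite{Bu}.

Conjecture \ref{LTC} holds if $L/\Q$ is abelian \cite{BuGr,Fl} and for a family of quaternion extensions of $\Q$ \cite{BuFl03}. Much is known for abelian extensions of imaginary quadratic fields \cite{Bl,BuHo}, and the minus part is known for abelian CM-extensions \cite{DKS}.

The results closest to ours are due to Johnston and Nickel and concern extensions of $\Q$ with group $\mathrm{Aff}(p)=\Fp\rtimes\Fp^\times$. In \cite{JN16} they prove the conjecture away from its $p$-part. In \cite{JN20} they prove the full conjecture at $s=1$ if $L$ is totally real and satisfies Leopoldt's conjecture at $p$. This second result rests on $p$-adic $L$-functions, which are not available for characters of mixed signature.

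We treat the $p$-part for Kummer extensions, whose non-linear character always has mixed signature. Throughout, $p$ is an odd prime.

\begin{property}[$*$]
A number field $K$ has Property $(*)$ if it has exactly one prime $\p$ above $p$ and the cyclotomic character maps the inertia group at $\p$ onto $\Z_p^\times$.
\end{property}

For example, $\Q$ and every field in which $p$ is inert have Property $(*)$.

\begin{teo_intro}\label{main}
Let $K$ have Property $(*)$, let $a\in K^\times$, and assume that $L=K(\mu_p,\sqrt[p]{a})$ is wildly ramified over $K$. Then Conjecture \ref{LTC} holds for $L/K$ if and only if it holds for $K(\mu_p)/K$.
\end{teo_intro}

\begin{remark_intro}
The assumption on $L$ means that $a$ is not a $p$-th power in $K_\p$. It implies that $G\simeq\mathrm{Aff}(p)$ and that $\p$ is totally ramified in $L$. For $K=\Q$ and a $p$-th power free integer $a$, it says that $p\mid a$ or $a^{p-1}\not\equiv1\pmod{p^2}$. We assume nothing about class numbers or about the other ramified primes. The method does not cover the tamely ramified Kummer extensions, or base fields with several primes above $p$.
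\end{remark_intro}

Together with \cite{BuGr,Fl} the theorem gives an unconditional result.

\begin{coroll_intro}\label{cor1}
Let $L/K$ be as in Theorem \ref{main} with $K/\Q$ abelian, for instance $K=\Q$. Then Conjecture \ref{LTC}, the lifted root number conjecture and Chinburg's $\Omega(3)$-conjecture hold for $L/K$.
\end{coroll_intro}

For quadratic extensions Conjecture \ref{LTC} follows from the class number formula. So for $p=3$ the base field need not be abelian.

\begin{coroll_intro}\label{cor2}
Let $K$ be any number field in which $3$ is inert. Then these three conjectures hold for every wildly ramified extension $K(\mu_3,\sqrt[3]{a})/K$.
\end{coroll_intro}

Finally, (\ref{functional}) combines with Breuning's local-global principle and his theorem on tame extensions \cite{Br}.

\begin{coroll_intro}
For the extensions in Corollaries \ref{cor1} and \ref{cor2}, one has $T\Omega(L/K,1)=0$ if and only if Breuning's local epsilon constant conjecture holds for $K_\p(\mu_p,\sqrt[p]a)/K_\p$.
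\end{coroll_intro}

Theorem \ref{main} amounts to a congruence modulo $p$ between $K(\sqrt[p]a)$ and $K(\mu_p)$. Neither field contains the other. However, both give rise to the centralizer of an element of order $p$ in $\mathrm{PGL}_p(K)$. We construct a top degree cohomology class on a space attached to $\mathrm{PGL}_p$ and compute its integral twice, from the fixed points of each of these two elements.

Several ingredients go back to earlier work. Brown \cite{Bro} derived congruences for zeta values from torsion elements of arithmetic groups, and Treumann and Venkatesh \cite{TV} applied Smith theory to locally symmetric spaces. Our auxiliary primes are chosen as in the theory of Kolyvagin systems of Mazur and Rubin \cite{MR}. The classes attached to them were suggested by Venkatesh's derived Hecke algebra \cite{Ve}.

Section \ref{conj} reduces the theorem to a congruence and ends with a plan of the remaining sections.

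{\bf Notations} We write $K^c$ for an algebraic closure of $K$, and $r_1$ and $r_2$ for the numbers of real and complex places. The absolute norm of a prime $\lambda$ is $\N\lambda$. We fix a primitive $p$-th root of unity $\zeta\in K^c$. The mod $p$ cyclotomic character is $\omega$, and $\Fp(k)$ is the module on which the Galois group acts by $\omega^k$. For a finitely generated abelian group $M$ we put $M_p=M\otimes\Z_p$. The cohomology of a space is sheaf cohomology, with coefficients in $\Fp$ unless stated otherwise, and $\beta$ is the Bockstein operator.

\section{The leading term conjecture}\label{conj}

Let $K$, $a$ and $L$ be as in Theorem \ref{main}. We fix $\theta$ with $\theta^p=a$ and put
\[
K'=K(\zeta),\quad F=K(\theta),\quad N=\gal(L/K'),\quad \Delta=\gal(L/F).
\]

\subsection{The shape of the conjecture}

Let $l$ be a prime and fix an isomorphism $\C\simeq\C_l$. The image of $T\Omega(L/K,0)$ in $K_0(\Z_l[G],\C_l)$ is represented by a homomorphism $x$ from the group of virtual characters of $G$ to $\C_l^\times$. It is unique up to determinants of elements of $K_1(\Z_l[G])$.

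We use the following facts from \cite{Bu} and \cite[Sec.~2 and 4]{BrBu}, valid for any Galois extension. The element $T\Omega(L/K,0)$ vanishes if and only if all of these images vanish. It is compatible with passage to subgroups and to quotients. It vanishes for $L=K$, by the class number formula. Consequently $x(V)\in\Z_l^\times$ for every virtual permutation character $V$.

The irreducible characters of $G$ are the powers of $\omega$ and $V_a=\Ind_\Delta^G1-1$. We put $V_1=\Ind_N^G1$. Modulo $p$ both $V_a$ and $V_1$ have the composition factors $\Fp(k)$, $0\le k\le p-2$. Hence for $l=p$ the class
\[
c(a/K):=x(V_a-V_1)\bmod p\ \in\Fp^\times
\]
does not depend on the representative $x$. All statements about it are meant for every isomorphism $\C\simeq\C_p$.

\begin{lemma}\label{criterion}
If $c(a/K)=1$, then Theorem \ref{main} holds for $L/K$.
\end{lemma}

\begin{proof}
One implication is compatibility with quotients. Assume that the conjecture holds for $K'/K$. For $l\ne p$ one has $\Z_l[G]\simeq\Z_l[\Delta]\times M_{p-1}(\Z_l)$ and $x(V_a)\in\Z_l^\times$, so the image at $l$ vanishes. This is the argument of \cite{JN16}.

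Let $l=p$. After multiplying $x$ by the determinant of a unit of $\Z_p[\Delta]$ we may assume that $x$ is $1$ on linear characters. Then $x(V_a)=1+py$ with $y\in\Z_p$. Let $e$ be a primitive idempotent of $\Z_p[\Delta]$. The unit $1+ye\,(p-\sum_{n\in N}n)$ acts trivially on the linear characters, and it has determinant $1+py$ on $V_a$.
\end{proof}

\subsection{Change of the base field}

\begin{lemma}\label{cyclic}
Let $E_1/E$ be cyclic of degree $p$ with group $C$, and let $x$ represent the image of $T\Omega(E_1/E,0)$ at $p$. Then $x(\Ind_1^C1)\equiv x(1)\pmod p$.
\end{lemma}

\begin{proof}
The assertion does not depend on the representative. By Swan's theorem, every projective $\Z[C]$-module has a free submodule of finite index prime to $p$. So we can write $T\Omega(E_1/E,0)=\partial(y)-[M]+[M']$ with $y\in\R[C]^\times$ and finite modules $M,M'$ of order prime to $p$, and we can take $x=y$. Passage to the trivial subgroup and to the trivial quotient gives
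\[
\prod_\chi \chi(y)=\pm|M|/|M'|,\qquad 1(y)=\pm|M^C|/|M'^C|.
\]
The two signs agree, because the non-trivial characters occur in complex conjugate pairs. Finally $|M|\equiv|M^C|$ and $|M'|\equiv|M'^C|\pmod p$.
\end{proof}

Let $\Sigma_r$ be the set of primes $\lambda\ne\p$ of $K$ which ramify in $L$.

\begin{prop}\label{reduction}
It suffices to prove $c(a/K)=1$ under the additional assumptions
\begin{equation}\label{R}
\N\lambda\not\equiv1\ (\mathrm{mod}\ p)\ \text{ for all }\lambda\in\Sigma_r,\qquad r_2\ge|\Sigma_r|,\qquad r_1+r_2\ge2.
\end{equation}
\end{prop}

\begin{proof}
Let $K_1/K$ be cyclic of degree $p$ and inert at $\p$. Then $K_1$ and $a$ satisfy the hypotheses of Theorem \ref{main}. Lemma \ref{cyclic} for $EK_1/E$ with $E=K,K',F$ shows that $c(a/K_1)=c(a/K)$.

By the Grunwald--Wang theorem we can choose $K_1$ ramified at all $\lambda\in\Sigma_r$ with $\N\lambda\equiv1\pmod p$. This removes those primes from $\Sigma_r$ and achieves the first and third conditions. If $K$ has a complex place, we continue with extensions which are also inert at the remaining primes of $\Sigma_r$, until the second condition holds. So we may assume the assertion known in two cases: when $K$ has a complex place, and when $\N\lambda\equiv1\pmod p$ for all $\lambda\in\Sigma_r$.

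Now let $K$ be totally real. We choose $b\in K^\times$ such that $a$ and $b$ are independent in $K_\p^\times/p$, and such that all prime divisors $\lambda\ne\p$ of $b$ have $\N\lambda\equiv1\pmod p$. For $K=\Q$ either $p$ or a prime $\equiv1+p\pmod{p^2}$ will do. Otherwise we take a totally positive generator of a prime ideal which is close to a suitable principal unit of $K_\p$.

The fields $F$ and $F_b=K(\sqrt[p]b)$ have complex places. They have Property $(*)$, because their completions have degree $p$ over $K_\p$ and lie in no abelian extension of $K_\p$. Therefore
\[
c(b/K)=c(b/F)=c(a/F_b)=1.
\]
Let $x$ be a representative for $LF_b/K$, and put $D_a=V_a-V_1$ and $D_b=V_b-V_1$. Lemma \ref{cyclic} over $K'$ gives $x(D_aV_1)\equiv x(D_bV_1)\equiv1\pmod p$. The permutation character of $F_b$ is $1+V_1+D_b$, so
\[
c(a/F_b)=c(a/K)\,x(D_aD_b),\quad\text{and likewise}\quad c(b/F)=c(b/K)\,x(D_aD_b).
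\]
It follows that $c(a/K)=1$.
\end{proof}

\subsection{Plan of the manuscript}

From now on we assume (\ref{R}). In Section \ref{setting} we express $c(a/K)$ through two numbers $\tau(a),\tau(1)\in\Fp^\times$. Each is a class number times a regulator modulo $p$. In Section \ref{spaces} we construct a finite covering $Y_1\to Y_a$, with an action of $\Z/p$ and an equivariant class of top degree on each of the two spaces. In Section \ref{fixed} we compute the integrals of these classes in terms of $\tau(a)$ and $\tau(1)$. Section \ref{proof} compares the results.

\section{The setting}\label{setting}

\subsection{Auxiliary primes}

We fix a prime $\ft\nmid2$ of $K$ of degree one, unramified over $\Q$ and in $L$, such that $\N\ft$ is a primitive root modulo $p^2$. We put $\Sigma=\Sigma_r\cup\{\ft\}$. Let $m\ge1$ be the integer, depending only on $p$, which is specified in Section \ref{eta}, and put $\Omega=L(\mu_{p^{m+1}})$.

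Let $\cQ$ be a finite set of degree one primes of $K$ which split completely in $\Omega$. Suppose that for each $\q\in\cQ$ we are given a homomorphism $\alpha_\q\colon K_\q^\times\to\Z/p^m$ which is surjective on the units. Such a homomorphism kills $\mu_p$. For $0\le k\le p-2$ let $\Sel_k\subseteq H^1(K,\Fp(k+1))$ consist of the classes which are
\begin{itemize}
\item zero at the primes in $\Sigma$,
\item in the kernel of $\alpha_\q$ on $H^1(K_\q,\Fp(k+1))=K_\q^\times\otimes\Fp(k)$ for $\q\in\cQ$,
\item represented by a unit at $\p$ if $k=0$, and arbitrary at $\p$ if $k\ne0$,
\item unramified at all other primes.
\end{itemize}
Let $\Sel_k^*\subseteq H^1(K,\Fp(-k))$ be defined by the dual conditions. We put $n_k=r_1+r_2$ for even $k$, $n_k=r_2$ for odd $k$, and
\[
e_k=\sum_{\lambda\in\Sigma}\dim H^0(K_\lambda,\Fp(k+1))-\dim H^0(K,\Fp(k+1)).
\]
Then $e_0=0$, and $e_k\le|\Sigma_r|$ by the choice of $\ft$. The Greenberg--Wiles formula \cite[(8.7.9)]{NSW} and (\ref{R}) give
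\begin{equation}\label{GW}
\dim\Sel_k-\dim\Sel_k^*=\begin{cases}n_0-1\ge1&\text{if }k=0,\\ n_k-e_k\ge0&\text{if }k\ne0.\end{cases}
\end{equation}

\begin{lemma}\label{Kolyvagin}
One can choose $\cQ$ and the $\alpha_\q$ such that $\Sel^*_k=0$ for all $k$.
\end{lemma}

\begin{proof}
As a $\Delta$-module, $\gal(\Omega/K')$ is $\Fp(1)\times\Z/p^m$. So the only classes in the groups $H^1(K,\Fp(i))$ which vanish over $\Omega$ are the multiples of $a\in H^1(K,\Fp(1))$ and of the character $\chi\in H^1(K,\Fp)$ which factors through $K(\mu_{p^2})$. The class $a$ is non-zero at $\p$. The class $\chi$ is ramified at $\p$ and non-zero at $\ft$. Hence restriction to $\Omega$ is injective on every $\Sel_k^*$ and on $\Sel_k$ for $k\ne0$. Its kernel on $\Sel_0$ has dimension at most one.

Suppose that $\Sel_k^*\ne0$. By (\ref{GW}) there are $c\in\Sel_k$ and $c^*\in\Sel_k^*$ which are both non-zero over $\Omega$. A group is not the union of two proper subgroups. So by Chebotarev's theorem there is a degree one prime $\q\notin\cQ$, split in $\Omega$, at which both classes are non-zero.

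For each $i$ let $R_i$ be the image in the plane $H^1(K_\q,\Fp(-i))$ of the group obtained from $\Sel_i^*$ by dropping the condition at $\q$. Adding $\q$ to $\cQ$ replaces the unramified line in this plane by the annihilator of $\ker\alpha_\q$, which is a ramified line.

By global reciprocity $R_k$ is orthogonal to $c$. It contains $c^*$, so it is the unramified line. Thus $\dim\Sel_k^*$ drops, for any choice of $\alpha_\q$. For $i\ne k$ the dimension can grow only if $R_i$ equals the new line. There are $p$ possibilities for the kernel of $\alpha_\q$ modulo $p$, and each $i$ excludes at most one of them. We can therefore decrease $\sum_i\dim\Sel_i^*$, and we conclude by induction.
\end{proof}

We fix such a choice, and let $S$ consist of $\p$, $\cQ$ and the archimedean places. For $K\subseteq E\subseteq L$ let $U(E)$ be the group of $S$-units of $E$ which are $\equiv1$ modulo all primes above $\Sigma$. It is torsion-free. Let $h(E)$ be the order of the corresponding ray class group of the ring of $S$-integers. We put $U=U(L)$.

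\begin{lemma}\label{classgroup}
The numbers $h(E)$ are prime to $p$.
\end{lemma}

\begin{proof}
Since $L/E$ is totally ramified above $\p$, it suffices to treat $E=L$. If $p\mid h(L)$, then the ray class group has a quotient isomorphic to some $\Fp(-k)$. The corresponding class field $\tilde L$ is Galois over $K$, and a decomposition group at $\p$ is a complement to $\gal(\tilde L/L)$. This splitting defines a non-zero class in $H^1(K,\Fp(-k))$. It vanishes at $\p$ and at $\cQ$ and is unramified outside $\Sigma$, so it lies in $\Sel_k^*=0$. This is a contradiction.
\end{proof}

\subsection{A representative for $T\Omega(L/K,0)$}

Let $X$ be the free abelian group on the places of $L$ above $S\setminus\{\p\}$. There is only one place above $\p$, so $X$ is isomorphic to the group of divisors of degree zero supported above $S$. The module $X_p$ is $\Z_p[G]$-projective. We write
\[
R\colon U\otimes\R\xrightarrow{\ \sim\ }X\otimes\R,\qquad y\mapsto-\sum_w\log|y|_w\,w
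\]
for the Dirichlet regulator. Let $L^*_{S,\Sigma}(V)$ be the leading term at $s=0$ of
\[
L_S(V,s)\prod_{\lambda\in\Sigma}\det\bigl(1-\N\lambda^{1-s}\varphi_\lambda\mid V^{I_\lambda}\bigr),
\]
where $\varphi_\lambda$ is a Frobenius element and $I_\lambda$ is the inertia group.

\begin{lemma}\label{representative}
There is a $\Z_p[G]$-isomorphism $\Phi\colon U_p\to X_p$. The image of $\pm T\Omega(L/K,0)$ at $p$ has a representative $x$ such that
\[
x(V)=L^*_{S,\Sigma}(V)\big/\det\bigl(R\circ\Phi^{-1}\mid(X\otimes V\otimes\C_p)^G\bigr)
\]
for all rational representations $V$ of $G$.
\end{lemma}

\begin{proof}
Put $S'=S\cup\Sigma_r$. Up to sign, $T\Omega(L/K,0)$ is the difference between the class of $L^*_{S',\{\ft\}}$ and the Euler characteristic, refined by the regulator, of the $\ft$-modified Tate sequence for $S'$. (See \cite{Bu} and \cite[Sec.~2]{BKS}. The modification at $\ft$ changes both terms by the class of the multiplicative groups of the residue fields above $\ft$.)

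After tensoring with $\Z_p$ this perfect complex maps to the sum, over the places $w$ above $\Sigma_r$, of the complexes $R\Gamma(L_w,\Z_p(1))[1]$, see \cite{BuFl98}. By Lemma \ref{classgroup} the map is surjective on cohomology, with kernels $U_p$ and $X_p$. So its fibre is a perfect complex with cohomology groups $U_p$ and $X_p$. As $X_p$ is projective and $U_p$ is torsion-free, $U_p$ is projective. The two modules have the same character, so they are isomorphic. The refined Euler characteristic of the fibre is represented by the determinant of $R\circ\Phi^{-1}$.

It remains to compute the contribution of $\lambda\in\Sigma_r$. Let $D$ be the decomposition group of $w\mid\lambda$. Then $R\Gamma(L_w,\Z_p(1))$ is the fibre of $1-\varphi_\lambda$ on the perfect complex $R\Gamma(K_\lambda^{\rm nr},\Z_p[D](1))$. Hence its determinant is canonically trivial over $\Z_p[D]$. The $V$-part of the inertia complex has cohomology groups $V^{I_\lambda}(1)$ and $V^{I_\lambda}$. Comparing the canonical trivialization with the one given by $-\log|\cdot|_w$ therefore yields the factor
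\[
\frac{\det(1-\N\lambda\,\varphi_\lambda\mid V^{I_\lambda})}{(\log\N\lambda)^{\dim V^D}\det(1-\varphi_\lambda\mid V^{I_\lambda}/V^D)}.
\]
For unramified $\lambda$ the same computation, with the same normalizations, shows that $T\Omega(L/K,0)$ does not depend on the chosen sets of places. The product of these factors over $\Sigma_r$ is $L^*_{S,\Sigma}(V)/L^*_{S',\{\ft\}}(V)$, as required.
\end{proof}

For a $\Z_p[G]$-module $M$ we put $\cU(M)=(U\otimes M)^G$ and $\cX(M)=(X\otimes M)^G$. Both functors are exact, and
\[
\cU(\Fp(k))=(U(K')\otimes\Fp(k))^\Delta\quad\text{has dimension}\quad n_k+|\cQ|.
\]

\subsection{Regulators modulo $p$}\label{rows}

A homomorphism $\psi\colon U\to\Fp$ induces maps $\psi\colon\cU(M)\to M$ which are natural in the $\Fp[G]$-module $M$. We use two kinds of such homomorphisms.

For each $v\in S\setminus\{\p\}$ we fix a place $w_v$ of $L$ whose decomposition group $G_v$ lies in $\Delta$. For $\q\in\cQ$ this gives an embedding $L\to K_\q$, and hence a homomorphism $\alpha_\q\colon U\to\Fp$.

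Next, since $K^\times$ has no $p$-torsion, we can fix a homomorphism $s\colon K^\times\to K^{c\times}$ with $s(y)^p=y$ and $s(a)=\theta$. We call a place $w$ of $K^c$ above $\lambda\in\Sigma$ \emph{adapted} if $s(y)\in K_\lambda$ for all $\lambda$-units $y\in K^\times$.

Every unit of $K_\lambda$ has a unique $p$-th root in $K_\lambda$, and $\gal(K^c/K')$ permutes the homomorphisms $K^\times\to K^{c\times}$ which extract $p$-th roots transitively. So adapted places exist above each $\lambda\in\Sigma$. They are permuted by $\gal(K^c/K(s(K^\times)))$, which surjects onto $\gal(K'/K)$. Hence they exist above each prime of $K'$ over $\Sigma$.

Let $w\ne w'$ be adapted. An element $y\in K^c$ which is $\equiv1$ modulo $w$ and $w'$ has unique $p$-th roots $y_w\equiv1\pmod w$ and $y_{w'}\equiv1\pmod{w'}$. We define a homomorphism $\psi_{w,w'}$ by $y_w/y_{w'}=\zeta^{\psi_{w,w'}(y)}$.

\begin{lemma}\label{bases}
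a) There are homomorphisms $\delta_1,\dots,\delta_{n_0}\colon K^\times\to\Fp$, with $\delta_1$ the valuation at $\p$, which together with the $\alpha_\q$ form a basis of the dual of $\cU(\Fp)$. The $\delta_i$ have no common zero on $\Sel_0\setminus\{0\}$.

b) For $1\le k\le p-2$ there are homomorphisms $\psi_{k,1},\dots,\psi_{k,n_k}$ of the form $\psi_{w,w'}$ which together with the $\alpha_\q$ form a basis of the dual of $\cU(\Fp(k))$.
\end{lemma}

\begin{proof}
Consider the Kummer map $\cU(\Fp(k))\to H^1(K,\Fp(k+1))$. An element $y^p$ of its kernel is determined by the residues of $y$ above $\Sigma$. These are $p$-th roots of unity, taken modulo the global ones. So the kernel has dimension at most $e_k$.

The common kernel of the $\alpha_\q$, and of $\delta_1$ if $k=0$, maps to $\Sel_k$. By (\ref{GW}) it has dimension at most $n_k$, or at most $n_0-1$ if $k=0$. Hence these linear forms are independent, and for $k=0$ their common kernel is $\Sel_0$. This proves a).

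For b) it remains to see that the $\psi_{w,w'}$ span the dual of $\cU(\Fp(k))$. Let $y\in U(K')$ represent an element which they all kill. Then $y_w$ is independent of $w$. So it lies in $K'(s(K^\times))$, and $y\in K^\times K'^{\times p}$. Since $k\ne0$, this forces $y_w\in K'$. Now $y_w\equiv1$ modulo all primes above $\Sigma$, so $y\in U(K')^p$.
\end{proof}

For $b\in K^\times$ let $A_b$ be the algebra generated over $K$ by an element $\theta_b$ with the relation $\theta_b^p=b$. Let $T_b$ be the torus with $T_b(K)=A_b^\times/K^\times$. We have $A_a=F$ and $A_1=K\times K'$.

For the rest of this section let $b\in\{a,1\}$. We label the $K$-algebra homomorphisms $\sigma_j\colon A_b\to L$ by $j\in\Fp$, so that $\sigma_j(\theta_a)=\zeta^j\theta$ and $\sigma_j(\theta_1)=\zeta^j$. This gives two actions of $G$ by affine permutations on
\[
P=\bigoplus_{j\in\Fp}\Z[j]\qquad\text{and}\qquad M=P\Big/\Z\sum_j[j].
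\]
We denote the resulting modules by $P_b$ and $M_b$. The character of $M_b$ is $V_b$. The two actions agree on $\Delta$. So
\[
(X\otimes M_b)^G=\bigoplus_{v\in S\setminus\{\p\}}M^{G_v}
\]
is the same lattice for both $b$. Let $d$ be its rank and $\fa$ the real vector space which it spans. We fix an orientation of $\fa$.

Let $U_b\subseteq T_b(K)$ be the group of elements which are represented locally by units outside $S$, and by principal units at $\Sigma$. Let $h_b$ be the class number of $T_b$ for this level, with no condition at $S$. By the snake lemma, $U(A_b)/U(K)$ is a subgroup of $U_b$ whose index divides $h(K)$, and
\begin{equation}\label{snake}
h_b=[U_b:U(A_b)/U(K)]\cdot h(A_b)/h(K).
\end{equation}
Thus $z\mapsto\sum_j\sigma_j(z)\otimes[j]$ identifies $U_b\otimes\Z_p$ with $\cU(M_b\otimes\Z_p)$, and $R$ identifies $U_b\otimes\R$ with $\fa$.

For $0\le k\le p-2$ we define $f_k\colon M\to\Fp$ by $f_k([j])=j^k$, with $0^0=1$. Let $\ell_1,\dots,\ell_d\colon U_b\to\Fp$ be the homomorphisms
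\[
\delta_i\circ\N_{A_b/K},\qquad f_k\circ\psi_{k,i}\quad(k\ge1),\qquad f_k\circ\alpha_\q\quad(k\ge0,\ \q\in\cQ),
\]
in a fixed order, with $\ell_1=\delta_1\circ\N_{A_b/K}$. For a positively oriented basis $z_1,\dots,z_d$ of $U_b$ we put
\[
\tau(b)=h_b\det\bigl(\ell_i(z_j)\bigr)\in\Fp.
\]
Finally, let $\epsilon$ be the product of the Legendre symbols $\bigl(\frac{\N\lambda}p\bigr)$ for $\lambda\in\Sigma_r$.

\begin{prop}\label{algebraic}
The numbers $\tau(a)$ and $\tau(1)$ are non-zero. One has $c(a/K)=1$ if and only if $\tau(1)=-\epsilon\,\tau(a)$.
\end{prop}

\begin{proof}
By the class number formula, the leading term of the $(S,\Sigma)$-zeta function of a field $E$ is $(-1)^{|\Sigma_E|-1}h(E)$ times the regulator of $U(E)$. Here $\Sigma_E$ is the set of primes of $E$ above $\Sigma$.

The absolute value of the determinant of $R$ from $U(A_b)$ to $\bigoplus_vP^{G_v}$ is $2^{r_1}$ times the regulator of $U(A_b)$. The same factor occurs for $K$, so it cancels in the quotient. Together with (\ref{snake}) and Lemma \ref{representative} this gives
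\[
x(V_b)=\epsilon_b\,h_b\det\bigl(\Phi\colon U_b\otimes\Z_p\to\cX(M_b\otimes\Z_p)\bigr).
\]
The determinant is taken in positively oriented $\Z$-bases, and $\epsilon_b$ is the sign of $L^*_{S,\Sigma}(V_b)$.

There are two primes of $F$ above $\ft$, and one above each $\lambda\in\Sigma_r$. Hence $\epsilon_a=-1$. There is one prime of $K'$ above $\ft$, and the number of primes above $\lambda$ is even if and only if $\N\lambda$ is a square modulo $p$. Hence $\epsilon_1=\epsilon$.

The subspaces $\bigcap_{i<k}\ker f_i$ form a filtration of $M/p$ which is stable under both actions of $G$. For both actions, $f_k$ identifies the $k$-th graded piece with $\Fp(k)$. The map $\ell=(\ell_1,\dots,\ell_d)$ on $\cU(M_b/p)$ is block triangular for the induced filtration, and its diagonal blocks are the isomorphisms of Lemma \ref{bases}. So $\ell$ is an isomorphism.

The determinant of $\Phi\circ\ell^{-1}$ can now be computed on the graded pieces, where nothing depends on $b$. Therefore $x(V_a-V_1)\equiv\epsilon_a\tau(a)/\epsilon_1\tau(1)\pmod p$.
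\end{proof}

\section{The spaces $Y_b$ and their cohomology classes}\label{spaces}

\subsection{Definition of $Y_b$}

Let $\bG=\mathrm{PGL}_p$ over $K$, and let $\cD_\infty$ be the symmetric space of the connected group $\bG(K\otimes\R)$. We fix an orientation of $\cD_\infty$. Its dimension is
\begin{equation}\label{dim}
r_1\Bigl(\frac{p(p+1)}2-1\Bigr)+r_2(p^2-1)=n_0(2p-1)+\sum_{k=1}^{p-2}n_k(2k+1).
\end{equation}

For $\q\in\cQ$ let $\cN_\q=(M\otimes K_\q^\times)\rtimes S_p$ be the normalizer of the diagonal torus in $\bG(K_\q)$. It acts on the apartment $M\otimes\R$, and we put
\[
\cL_\q=\bG(K_\q)\times^{\cN_\q}(M\otimes\R).
\]
This is the space of pairs consisting of an apartment of the Bruhat--Tits building and a point on it.

Let $\Ch$ be the discrete set of chambers of the building of $\bG(K_\p)$. We regard a chamber as a chain of lattices $(\Lambda_i)_{i\in\Z}$, with $\Lambda_i/\Lambda_{i+1}$ of length one and $\Lambda_{i+p}=\p\Lambda_i$. We number it so that $\Lambda_0$ has the same volume as the standard lattice. Put
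\[
\cD=\cD_\infty\times\prod_{\q\in\cQ}\cL_\q\times\Ch\times\bG(\A^{S\cup\Sigma})/\bG(\hat\oo^{S\cup\Sigma}),
\]
where the superscript denotes the omitted places.

Let $b\in\{a,1\}$ and $\lambda\in\Sigma$. If $b=1$ or $\lambda=\ft$, let $\cK_{b,\lambda}\subset\bG(K_\lambda)$ be the principal congruence subgroup of level $\lambda$, and let $g_{b,\lambda}$ be the permutation matrix of a $p$-cycle. If $b=a$ and $\lambda\in\Sigma_r$, we identify $K_\lambda^p$ with the field $F\otimes_KK_\lambda$ by means of an integral basis. We then let $\cK_{a,\lambda}$ be the pro-unipotent radical of the Iwahori subgroup which fixes the chain of fractional ideals, and let $g_{a,\lambda}$ be multiplication by $\theta$.

In all cases $g_b=(g_{b,\lambda})_\lambda$ has order $p$ and normalizes $\cK_b=\prod_\lambda\cK_{b,\lambda}$. We set
\[
\Gamma_b=\bG(K)\cap\cK_b,\qquad\Gamma_b^+=\bG(K)\cap\langle g_b\rangle\cK_b,\qquad Y_b=\Gamma_b\backslash\cD.
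\]
These groups act properly on $\cD$. The group $\Gamma_b$ acts freely, because $\cK_{b,\ft}$ is torsion-free. By weak approximation $C=\Gamma_b^+/\Gamma_b$ is cyclic of order $p$, with generator $g_b$, and it acts on $Y_b$. Let $t\in H^1(C)$ take the value $1$ on this generator, and put $u=\beta t$. Moreover $Y_1\to Y_a$ is a covering of degree
\begin{equation}\label{degree}
[\cK_a:\cK_1]=\prod_{\lambda\in\Sigma_r}\N\lambda^{p(p-1)/2}\equiv\epsilon\pmod p.
\end{equation}

The space $Y_b$ is covered by boxes $\R^D\times\Theta$, where $D=\dim\cD_\infty+(p-1)|\cQ|$ and $\Theta$ is compact and open in $\prod_\q\bG(K_\q)/\cN_\q$. We call an open subgroup of $\prod_\q\bG(K_\q)$ \emph{small} if it is a product of pro-$\N\q$ groups. Let $\mu(\Theta)\in\Fp$ be the number of orbits in $\Theta$ of a small subgroup which preserves $\Theta$. Since the $\N\q$ are primes $\equiv1\pmod p$, this does not depend on the subgroup. So $\mu$ is an invariant $\Fp$-valued measure.

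Let $\fo$ be the orientation sheaf of the $\R^D$-directions. It is defined by the sign characters of the groups $\cN_\q$. For a box, $H^D_c(\R^D\times\Theta,\fo)$ is the space of locally constant functions on $\Theta$, and the higher groups vanish. By Mayer--Vietoris, integration against $\mu$ therefore defines a map
\[
\int\colon H_c^D(Y_b,\fo)\longrightarrow\Fp.
\]
Pull-back along a finite covering multiplies it by the degree.

We now construct classes in $H^*_C(Y_b)=H^*_{\Gamma_b^+}(\cD)$, and in the analogous groups with twisted coefficients or compact support.

\subsection{The classes attached to $\alpha_\q$}\label{eta}

The group $M\rtimes S_p$ acts on $M\otimes\R$. The Thom class of the discrete invariant subset $M$ is an element
\[
\eta\in H^{p-1}\bigl(M\rtimes S_p,\Fp(\mathrm{sgn})\bigr).
\]
Its restriction to $M$ is a non-zero multiple of $f_0f_1\cdots f_{p-2}$. If $\sigma$ is a $p$-cycle, then an element $(y,\sigma)$ has order $p$ and has a unique fixed point. This point lies in $M$ if and only if $y\in(1-\sigma)M=\ker f_0$. So $\eta$ vanishes on $\langle(y,\sigma)\rangle$ if $f_0(y)\ne0$.

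We have $H^*(M)=\varinjlim_m H^*(M/p^m)$. By the Hochschild--Serre spectral sequence, $\eta$ is therefore inflated from $(M/p^m)\rtimes S_p$ for some $m$. We fix such an $m$ and such a class on $(M/p^m)\rtimes S_p$.

Now $\alpha_\q$ gives a homomorphism $\cN_\q\to(M/p^m)\rtimes S_p$, and hence a $\bG(K_\q)$-equivariant torsor on $\cL_\q$. Our class defines a characteristic class $\eta_\q$ of this torsor. It is equivariant, has degree $p-1$, and has coefficients in the orientation sheaf of $\cL_\q$.

\subsection{The classes attached to $\psi_{k,i}$}

The rule $\rho(\gamma)=\tilde\gamma/s(\det\tilde\gamma)$, for any lift $\tilde\gamma\in\GL_p(K)$ of $\gamma$, defines a homomorphism $\rho\colon\bG(K)\to\mathrm{SL}_p(K^c)$.

The regular representation of $A_b$ embeds $T_b$ in $\bG$. By weak approximation we can choose the embedding so that the image $\gamma_b$ of $\theta_b$ lies in $g_b\cK_b$. Put $\Pi_b=T_b(K)\cap\Gamma_b$. This is a free abelian group. Its elements are represented by principal units at $\Sigma$, so the forms $\ell_i$ are defined on it.

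\begin{lemma}\label{theta}
Let $1\le k\le p-2$ and let $w\ne w'$ be adapted places. There are classes $\vartheta_b\in H^{2k+1}(\Gamma_b^+)$, for $b\in\{a,1\}$, with the following properties.

a) The restriction of $\vartheta_b$ to $\Pi_b\times\langle\gamma_b\rangle$ is $(f_k\circ\psi_{w,w'})\,u^k$.

b) The classes $\vartheta_a$ and $\vartheta_1$ have the same restriction to $\Gamma_1$.
\end{lemma}

\begin{proof}
We use a relative form of Grothendieck's Chern classes of representations \cite{Gro}. Cohomology of simplicial schemes is \'etale cohomology, and we identify $\mu_p$ with $\Fp$ by means of $\zeta$.

Let $O\subset K^c$ be the intersection of the valuation rings of $w$ and $w'$. Let $\partial\subset\mathrm{Spec}\,O$ consist of the two closed points. The local rings of $O$ are strictly henselian. So $\mathrm{Spec}\,O$ is acyclic, and $H^*(\mathrm{Spec}\,O,\partial)$ is $\Fp$ in degree one. For any group $\Gamma$ this gives
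\[
H^{2k+2}(B\Gamma\times\mathrm{Spec}\,O,\,B\Gamma\times\partial)=H^{2k+1}(\Gamma).
\]

Let $\Lambda_b\subset(K^c)^p$ be the following $O$-lattice. At a place above $\lambda$ it is the standard lattice, unless $b=a$ and $\lambda\in\Sigma_r$. In that case it is the unit ball of the norm given by the barycentre of the chosen chamber. Then $\rho(\Gamma_b^+)$ preserves $\Lambda_b$. Since $w$ and $w'$ are adapted, $\rho(\Gamma_b)$ acts trivially over $\partial$, and $C$ acts there by its regular representation. We choose a basis of $\Lambda_b$ in which $\rho$ agrees over $\partial$ with the representation $\rho_0=\mathrm{diag}(\zeta^{jt})_{j\in\Fp}$.

Let $\pi_k\in H^{2k+2}(B\GL_p)$ be the sum of the $(k+1)$-st powers of the Chern roots. The cohomology of $B(\GL_p\times\GL_p)$ relative to the diagonal is the kernel of restriction to the diagonal, so it contains $\pi_k\otimes1-1\otimes\pi_k$. We pull this class back by $(\rho,\rho_0)$ and obtain $\vartheta_b\in H^{2k+1}(\Gamma_b^+)$.

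On $\Pi_b\times\langle\gamma_b\rangle$ the lattice $\Lambda_b$ splits into eigenlines for $\rho(\gamma_b)$. On the $j$-th line $\gamma_b$ acts by $\zeta^j$, and $z\in\Pi_b$ acts by $\chi_j(z)=\sigma_j(z)/s(\N_{A_b/K}z)$. On the diagonal tori our universal class has the form
\[
\sum_j(y_j^{k+1}-y_j'^{\,k+1})=\sum_j(y_j-y_j')(y_j^k+\dots+y_j'^{\,k}).
\]
Since $\Pi_b$ is free abelian, both $y_j$ and $y'_j$ pull back to $ju$. By the Kummer sequence for the sheaf of units which are $1$ on $\partial$, the relative class $y_j-y_j'$ pulls back to $\psi_{w,w'}\circ\chi_j$. Both statements hold up to universal signs. As $\sum_jj^k=0$, the result is $\pm(k+1)(f_k\circ\psi_{w,w'})u^k$. Dividing $\vartheta_b$ by $\pm(k+1)$ gives a).

For b) let $\varpi\in K$ be a uniformizer at all primes of $\Sigma$. Let $\mathcal G$ be the smooth $O$-model of $\GL_p$ with points $1+\varpi M_p(O)$. Then $\rho(\Gamma_1)\subset\mathcal G(O)$. By smooth base change, $H^*(B\mathcal G)$ is the cohomology of the generic fibre $B\GL_{p,K^c}$. The closed fibres of $\mathcal G$ are affine spaces. So $\pi_k$ has a unique lift to $H^{2k+2}(B\mathcal G,B\mathcal G_\partial)$.

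For both values of $b$, the group scheme $\mathcal G$ acts on $\Lambda_b$, and it acts trivially over $\partial$. Hence both restrictions in b) are obtained by pulling back this unique lift.
\end{proof}

We write $\vartheta_{b,k,i}$ for the class attached to $\psi_{k,i}$.

\subsection{The classes attached to $\delta_i$}\label{kappa}

We regard $\delta_i$ as a character of $\bG(K)$ through the determinant, and put
\begin{equation}\label{kappadef}
\kappa_{b,i}=\bigl(\delta_i-\delta_i(b)t\bigr)\prod_{y\in\Fp,\ y\ne\delta_i(b)}(\beta\delta_i-yu)\ \in H^{2p-1}(\Gamma_b^+).
\end{equation}
The restriction to $\Gamma_b$ is $\delta_i(\beta\delta_i)^{p-1}$, for both $b$. Since $Y_b$ is not compact, we need a lift of $\kappa_{b,1}$ to cohomology with compact support.

Let $\Gamma'=\bG(K)\cap\langle g_{1,\ft}\rangle\cK_{1,\ft}$, which contains both groups $\Gamma_b^+$. The characters $\delta_1$ and $t$ map $\Gamma'$ onto $E=\Fp^2$. Let $\Gamma''$ be the kernel. Let $\mathcal T$ be the Tits building of $K^p$, whose simplices are the flags of proper non-zero subspaces. Then
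\[
B=\Gamma''\backslash(\mathcal T\times\Ch)
\]
is a cell complex of dimension $p-2$ with an action of $E$. Let $B_0$ be the set of its vertices which come from lines or hyperplanes.

For a subspace $W$ and a chamber $\Lambda$, let $J(W,\Lambda)\subset\Z/p$ be the set of $i$ such that $\Lambda_i$ and $\Lambda_{i+1}$ have different intersections with $W\otimes K_\p$. It has $\dim W$ elements, and
\[
J(\gamma W,\gamma\Lambda)=J(W,\Lambda)+\delta_1(\gamma).
\]
So all cell stabilizers in $E$ lie in $\ker\delta_1$. Since $\N\ft$ is a primitive root, the only proper non-zero subspaces modulo $\ft$ which are stable under $g_{1,\ft}$ are a line and a complementary hyperplane. So $E$ acts freely on the cells outside $B_0$. Hence $H^i_E(B,B_0)=0$ for $i\ge p-1$. Writing $cB$ for the cone on $B$, we obtain
\begin{equation}\label{cone}
H_E^{2p-1}(cB,B)\xrightarrow{\ \sim\ }H_E^{2p-1}(cB,B_0).
\end{equation}

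We define $\jmath\colon B_0\to\Z/p$ as the element of $J(W,\Lambda)$ if $W$ is a line, and as the element missing from it if $W$ is a hyperplane. This function trivializes the torsor $\delta_1$ on $B_0$, so it gives a lift $\delta^\rel\in H^1_E(cB,B_0)$ of $\delta_1$. Our sign conventions are as follows. A character $\delta$ takes the value $\delta(\gamma)$ on a path from $y$ to $\gamma y$. The class $\delta^\rel$ takes the value $\jmath(y_1)-\jmath(y_0)$ on a path from $y_0\in B_0$ to $y_1\in B_0$.

For $i=1$ exactly one factor in (\ref{kappadef}) equals $\delta_1$ or $\beta\delta_1$. We replace it by $\delta^\rel$ or $\beta\delta^\rel$. By (\ref{cone}) this gives a class $\kappa_b^\rel\in H^{2p-1}_E(cB,B)$. The subgroup $E_0=\ker t$ acts freely on $B$, so $H^{2p-1}_{E_0}(cB,B)$ injects into $H^{2p-1}(E_0)$. Thus $\kappa^\rel_a$ and $\kappa_1^\rel$ agree on $E_0$.

We transfer these classes to $Y_b$ by reduction theory. At each $\lambda\in\Sigma$ we fix the norm used to define $\Lambda_b$. At $\p$ we use the barycentre of the chamber. A point of $\cD$ then determines an adelic norm on $K^p$ up to scaling, and hence degrees $\deg W$ of subspaces and a Harder--Narasimhan flag. Let $d_W$ be the drop of the slope at $W$ if $W$ belongs to this flag, and $0$ otherwise. The functions $d_W$ are continuous, and locally only finitely many are non-zero. The set where $\sum_Wd_W\le1$ is compact modulo $\Gamma_b$. See \cite{Gra}, and \cite{Ga} for adelic norms.

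The numbers $d_W$ and the chamber define an equivariant map $\cD\to cB$ which sends the set where $\sum_W d_W\ge1$ to $B$. Pulling back $\kappa_b^\rel$ gives a lift
\[
\kappa^c_b\in H^{2p-1}_{C,c}(Y_b)
\]
of $\kappa_{b,1}$. The norms at $\Sigma$ for $b=a$ and for $b=1$ are joined by a segment of $\Gamma_1$-invariant norms. This gives a homotopy between the two maps to $(cB,B)$. So, if we forget the actions of $C$, then $\kappa_1^c$ is the pull-back of $\kappa_a^c$.

By (\ref{dim}) we can now define
\[
\xi_b=\kappa_b^c\cdot\prod_{i=2}^{n_0}\kappa_{b,i}\cdot\prod_{k=1}^{p-2}\prod_{i=1}^{n_k}\vartheta_{b,k,i}\cdot\prod_{\q\in\cQ}\eta_\q\ \in H^D_{C,c}(Y_b,\fo).
\]
As a non-equivariant class, $\xi_1$ is the pull-back of $\xi_a$. By (\ref{degree}) we obtain
\begin{equation}\label{comparison}
\int_{Y_1}\xi_1=\epsilon\int_{Y_a}\xi_a.
\end{equation}

\section{The computation of $\int\xi_b$}\label{fixed}

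In this section we fix $b\in\{a,1\}$ and write $Y=Y_b$.

\subsection{The fixed point set}\label{fixedset}

A point of $Y^C$ lifts to a point of $\cD$ which is fixed by a unique $\gamma\in\bG(K)\cap g_b\cK_b$. This element has order $p$. As $\cK_b$ has pro-order prime to $p$, the element $\gamma$ is $\cK_b$-conjugate to $g_b$. In particular its eigenvalues are distinct.

So $\gamma$ is the image of $\theta_{b'}$ under a regular representation of $A_{b'}$, where $b'=\det\gamma\in K^\times/p$. The quotient $b'/b$ is a $p$-th power at the primes of $\Sigma$. Neither $K$ nor any $K_\lambda$ with $\lambda\in\Sigma$ contains $\mu_p$. Hence over these fields the centralizer of $\gamma$ is $T=T_{b'}$. By weak approximation for $T$, the class $b'$ determines $\gamma$ up to $\Gamma_b$-conjugacy. Thus $Y^C$ is the disjoint union of open and closed subsets
\[
Z_{b'}=\Pi\backslash\cD^\gamma,\qquad \Pi=T(K)\cap\Gamma_b.
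\]
The group $\Pi$ is free abelian. If $b'\ne1$, then $\gamma$ stabilizes no proper non-zero subspace of $K^p$. So all $d_W$ vanish on these $Z_{b'}$, and their union is compact.

We describe the factors of $\cD^\gamma$. In $\cD_\infty$ the fixed set is the flat of $T(K\otimes\R)$. At a prime $v\notin S\cup\Sigma$, a fixed point exists only if $p$ divides $v(b')$, and then the fixed set is $T(K_v)/T(\oo_v)$. The set $\Ch^\gamma$ consists of finitely many $T(K_\p)$-orbits, by the Jordan--Zassenhaus theorem.

A point $[g,y]\in\cL_\q$ is fixed if and only if $n=g^{-1}\gamma g$ lies in $\cN_\q$ and fixes $y$. There are two cases.

\medskip\noindent
{\bf Case 1:} $n$ is diagonal.\\
This occurs if and only if $b'$ is a $p$-th power in $K_\q$. These points form the apartment of the split torus $T(K_\q)$.

\medskip\noindent
{\bf Case 2:} $n$ maps to a $p$-cycle.\\
The $\cN_\q$-conjugacy class of such an $n$ is determined by its determinant. So these points form finitely many open $T(K_\q)$-orbits. The centralizer of $n$ in $\cN_\q$ is generated by $n$ and a diagonal element of order $p$, and the lifts of these two elements to $\GL_p$ do not commute. Hence the stabilizer in $T(K_\q)$ of such a point is $\langle\gamma\rangle$.

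On such an orbit the torsor of Section \ref{eta} reduces to the group $\langle n\rangle$. So $\eta_\q$ restricts to a multiple of $u^{(p-1)/2}$. It restricts to zero if $\alpha_\q(b')\not\equiv0\pmod p$.

\medskip
In particular $Y^C$ is again covered by boxes. We give it the transverse measure which counts orbits of small subgroups of $\prod_\q T(K_\q)$.

\begin{lemma}\label{localization}
Let $\xi\in H^D_{C,c}(Y,\fo)$. Write $Y^C$ as a disjoint union of open and closed subsets $Z$ on which the normal representation of $C$ in the $\R^D$-directions is constant. Let $e_Z\in H^*(C)$ be its Euler class, for a chosen orientation. Suppose that $\xi|_Z=e_Z\,\omega_Z$, where $\omega_Z$ is a compactly supported class of top degree on $Z$. Then
\[
\int_Y\xi=\sum_Z\int_Z\omega_Z.
\]
\end{lemma}

\begin{proof}
Every fixed point has arbitrarily small invariant neighbourhoods $\R^D\times\Theta$, where $C$ acts linearly on $\R^D$, and $\Theta$ is the orbit of a fixed point under a small subgroup $H$ normalized by $\gamma$. Since $H$ has pro-order prime to $p$, the set $\Theta^C$ is a single orbit of $H^\gamma$. So $\Theta$ and $\Theta^C$ both have measure $1$.

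The equivariant Thom class of $\{0\}\times\Theta$ has integral $1$. It restricts to $e_Z$ times the Thom class of $\{0\}\times\Theta^C$ in $Z$, which also has integral $1$. The latter classes generate the top cohomology of $Z$ with compact support. By subtracting Thom classes we can therefore assume that $\xi$ vanishes on $Y^C$.

Then $\xi$ comes from $H^D_{C,c}(Y\setminus Y^C,\fo)=H^D_c((Y\setminus Y^C)/C,\fo)$. This group is generated by classes supported in small boxes. The pull-back to $Y$ of such a class is a sum of $p$ translates, so its integral is zero.
\end{proof}

\subsection{The restriction of $\xi_b$}

Suppose first that $b'=1$. Then $K^p=W_-\oplus W_+$, where $W_-$ is the line fixed by $\gamma$ and $W_+\simeq K'$. We identify $T(K)$ with $K'^\times$, acting trivially on $W_-$. The function
\[
\nu=\deg W_+-(p-1)\deg W_-
\]
is proper on $Z_1$. Translation by an id\`ele of $K'$ adds the logarithm of its norm to $\nu$.

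On $Z_1$ the Harder--Narasimhan flag is $\gamma$-stable. It is $W_+$ for $\nu\gg0$ and $W_-$ for $\nu\ll0$. Let $[\nu]\in H^1_c(Z_1)$ be the pull-back of the positive generator of $H_c^1(\R)$. By our conventions $\delta^\rel$ pulls back to
\begin{equation}\label{iota}
\iota\cdot[\nu],\qquad\text{where}\quad\iota(\Lambda)=\jmath(W_+,\Lambda)-\jmath(W_-,\Lambda).
\end{equation}
The function $\iota$ is constant on $T(K_\p)$-orbits of chambers. The class (\ref{iota}) lifts to integral cohomology, so $\beta\delta^\rel$ pulls back to zero.

\begin{lemma}\label{others}
The class $\xi_b$ vanishes on $Z_{b'}$ for $b'\ne b$.
\end{lemma}

\begin{proof}
Since $\Pi$ is free abelian, $\beta\delta_i$ restricts to $\delta_i(b')u$ on $\Pi\times\langle\gamma\rangle$. If $\delta_i(b')\ne\delta_i(b)$, then one factor in (\ref{kappadef}) vanishes. If $i=1$ and $b'=1$, this is the factor $\beta\delta^\rel$, which vanishes with compact support as we have just seen.

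Now suppose that $\delta_i(b')=\delta_i(b)$ for all $i$. The valuations of $b'/b$ outside $\cQ$ are then divisible by $p$. By Lemma \ref{bases} a) the class $b'/b$ does not lie in $\Sel_0$. So $\alpha_\q(b')\equiv\alpha_\q(b'/b)\not\equiv0\pmod p$ for some $\q$. At this prime only Case 2 occurs, and $\eta_\q$ vanishes on $Z_{b'}$.
\end{proof}

We turn to $Z_b$ and take $\gamma=\gamma_b$. The factors of $\xi_b$ restrict as follows.
\begin{itemize}
\item By Wilson's theorem $\kappa_{b,i}$ restricts to $-(\delta_i\circ\N_{A_b/K})\,u^{p-1}$. For $b=1$ the class $\kappa_1^c$ restricts to $-\iota[\nu]\,u^{p-1}$.
\item By Lemma \ref{theta} the class $\vartheta_{b,k,i}$ restricts to $(f_k\circ\psi_{k,i})\,u^k$.
\item In Case 1 the class $\eta_\q$ restricts to a fixed non-zero multiple of $\prod_k(f_k\circ\alpha_\q)$. Indeed, the homomorphism $\Pi_b\times\langle\gamma_b\rangle\to M/p^m$ kills $\gamma_b$, because $\alpha_\q(\zeta)=0$, and so it lifts to $M$.
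\item In Case 2 the class $\eta_\q$ restricts to a multiple of $u^{(p-1)/2}$.
\end{itemize}

We divide $Z_b$ into pieces by choosing a $T(K_\p)$-orbit in $\Ch^\gamma$ and, for each $\q$, either the apartment or one orbit of Case 2. On each piece $\xi_b$ is a power of $u$ times a class of top degree. Each $e_Z$ is a non-zero multiple of the same power of $u$. So Lemma \ref{localization} applies.

\begin{lemma}\label{case2}
A piece which is of Case 2 at some $\q$ contributes zero.
\end{lemma}

\begin{proof}
In the definition of the piece we replace the factor $T(K_\q)/\langle\gamma\rangle$ by $T(K_\q)/T(\oo_\q)$. The group $\Pi_b$ still acts freely. Our class of top degree is a product of characters of $\Pi_b$ and possibly $[\nu]$, so it is pulled back from the new quotient. The fibres $T(\oo_\q)/\langle\gamma\rangle$ have measure $(\N\q-1)^{p-1}/p$, which is divisible by $p$.
\end{proof}

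\subsection{The contribution of the prime $\p$}

\begin{prop}\label{geometric}
There is a constant $c_0\in\Fp^\times$ such that
\[
\int_{Y_a}\xi_a=c_0\,\tau(a)\qquad\text{and}\qquad\int_{Y_1}\xi_1=-c_0\,\tau(1).
\]
\end{prop}

\begin{proof}
For $v\in S\setminus\{\p\}$ the place $w_v$ gives an element $\theta\in K_v$. Hence it gives an isomorphism $A_a\otimes K_v\simeq A_1\otimes K_v$ which respects the $\sigma_j$. So some element of $\prod_{v\in S\setminus\{\p\}}\bG(K_v)$ conjugates $\gamma_a$ to $\gamma_1$, and identifies the flats, the apartments and their normal representations.

In both cases we identify the product of the flat and the apartments with $\fa$, so that the torus acts by translations through $R$. The Euler class, the orientations and the constants in the restriction of $\xi_b$ then combine to one factor $c_0\ne0$ which does not depend on $b$.

Let $T^0$ be the maximal compact subgroup of $T(K_\p)$, and let $T^+$ be its pro-$p$ Sylow subgroup. Put
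\[
Z^0=\Pi_b\backslash\bigl(\fa\times T(K_\p)/T^0\times T(\A^{S\cup\Sigma})/T(\hat\oo^{S\cup\Sigma})\bigr).
\]
By weak approximation $Z^0$ consists of $h_b$ copies of $U_b\backslash(\fa\times T(K_\p)/T^0)$.

By Lemmas \ref{others} and \ref{case2}, the remaining pieces are indexed by the $T(K_\p)$-orbits in $\Ch^\gamma$. If an orbit has stabilizer $H$, then its piece covers $Z^0$ with degree $[T^0:H]$, and the class to be integrated is pulled back from $Z^0$. So only chambers fixed by $T^+$ contribute.

\medskip
Let $b=a$. The extension $F\otimes K_\p$ of $K_\p$ is totally ramified of degree $p$, so $T(K_\p)=T^0=T^+$. The lattices of a chamber fixed by this group are stable under the units of $F\otimes K_\p$. Hence the only such chamber is the chain of fractional ideals. We obtain
\[
\int_{Y_a}\xi_a=c_0\,h_a\int_{\fa/U_a}\ell_1\cdots\ell_d=c_0\,\tau(a).
\]

\medskip
Let $b=1$. Let $\oo'$ and $\PP$ be the valuation ring and maximal ideal of $K_\p(\zeta)$. Then $T^0=\oo'^\times$ and $T^+=1+\PP$. A lattice is stable under $T^+$ if and only if it is a module over the local ring
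\[
\{(y,y')\in\oo_\p\times\oo':y\equiv y'\bmod\PP\},
\]
whose maximal ideal is $\p\times\PP$. So such a lattice is of one of two kinds. Either it is \emph{split}, that is, equal to some $\Lambda(i,j)=\p^i\oplus\PP^j$. Or it is one of the $\N\p-1$ non-split lattices between $\Lambda(i,j)$ and $\Lambda(i+1,j+1)$. The only maximal submodule of a non-split one is $\Lambda(i+1,j+1)$.

One period of a chamber fixed by $T^+$ leads from some $\Lambda(i,j)$ to $\Lambda(i+1,j+p-1)$. So the first index increases exactly once, and this can happen in two ways.

If all lattices of the chamber are split, then the step at which the intersection with $W_-$ changes is the step at which the intersection with $W_+$ does not. So $\iota=0$.

Otherwise the period contains exactly one segment
\[
\Lambda(i,j')\supset\Lambda'\supset\Lambda(i+1,j'+1)
\]
with $\Lambda'$ non-split. Both intersections change at the first of these steps, and neither changes at the second. So $\iota=1$. The lattice $\Lambda'$ determines the chamber. These chambers form a single $T(K_\p)$-orbit with stabilizer $T^+$, and $[T^0:T^+]=\N\p-1\equiv-1\pmod p$. Therefore
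\[
\int_{Y_1}\xi_1=-c_0\int_{Z^0}[\nu]\,\ell_2\cdots\ell_d.
\]

It remains to evaluate this integral. The map $v_\p\circ\N_{K'/K}$ identifies $T(K_\p)/T^0$ with $\Z$. Since $d\ge2$, we can choose a positively oriented basis $z_1,\dots,z_d$ of $U_1$ on which this map has the values $e,0,\dots,0$ with $e>0$. Then $Z^0$ consists of $h_1e$ copies of $\fa/\langle z_2,\dots,z_d\rangle$. By the product formula, translation by $z_1$ in $\fa$ increases $\nu$ by $e\log\N\p>0$. Hence the integral equals
\[
h_1\,e\det\bigl(\ell_i(z_j)\bigr)_{i,j\ge2}=\tau(1).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

By Lemma \ref{criterion} we have to show that $c(a/K)=1$. By Proposition \ref{reduction} we may assume (\ref{R}). Proposition \ref{geometric} and (\ref{comparison}) then give
\[
-c_0\,\tau(1)=\int_{Y_1}\xi_1=\epsilon\int_{Y_a}\xi_a=\epsilon\,c_0\,\tau(a).
\]
So $\tau(1)=-\epsilon\,\tau(a)$, and Proposition \ref{algebraic} yields $c(a/K)=1$. \qed

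\begin{remark_intro}
The sign can be checked by hand in the smallest example. Let $K=\Q$, $p=a=3$, $\ft=(5)$ and $\cQ=\emptyset$. Then $d=1$ and $\epsilon=1$, and we orient $\fa$ by $\log|\sigma_1/\sigma_0|$. One finds $h_a=h_1=1$. The positive generator of $U_a$ is $\theta^{-1}(\theta^2-2)^8$, of norm $3^{-1}$. The positive generator of $U_1$ is $-9\in\Q(\mu_3)$, of norm $3^4$. Thus $\tau(a)=-1$ and $\tau(1)=1$ in $\mathbb F_3$.
\end{remark_intro}

\end{document}
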